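\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\p}{\partial}
\newcommand{\bR}{\mathbb R}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\spin}{\mathsf{spin}}
\newcommand{\co}{\colon}

\title[Psc on pseudomanifolds of arbitrary depth]{A classification of simply connected spin pseudomanifolds\\ of positive scalar curvature, in arbitrary depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a compact $n$-dimensional pseudomanifold of arbitrary depth, with spin regular part and nonempty singular locus $\beta X$. We ask when the regular part carries a metric of positive scalar curvature in the bi-Lipschitz class of the conic, or wedge, metrics. The answer is given by one class $\alpha_\beta(X)\in KO_{n-1}(\beta X)$, the obstruction to extending the $KO$-fundamental class of the regular part over $X$. If $\beta X$ has codimension at least four, a lower bound on the scalar curvature already forces $\alpha_\beta(X)=0$. If the codimension is at least six, and the regular part and the links are simply connected, then $\alpha_\beta(X)=0$ implies that a metric of positive scalar curvature exists. The links need have no symmetry, and the singular locus need not be spin or simply connected. For a depth-one space with spin singular stratum, the condition says that the family index of the link bundle vanishes.
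\end{abstract}
\keywords{positive scalar curvature, pseudomanifold, wedge metric, manifold with corners, bordism, $K$-homology}
\subjclass[2020]{Primary 53C21; Secondary 58J22, 53C27, 19K33, 55N22}
\maketitle

\section{Introduction}\label{sec:intro}

A closed simply connected spin manifold of dimension at least five has a metric of positive scalar curvature (psc) exactly when its $\alpha$-invariant vanishes \cite{GL,St1}. The aim of the program in \cite{Bo,BR,BPR1,BPR2} is a theorem of this kind for singular spaces.

Botvinnik, Piazza and Rosenberg \cite{BPR1} consider a space $M_\Sigma$ of depth one. It is obtained from a compact manifold $M$ by collapsing the fibers of a bundle $L\to\p M\xrightarrow{\varphi}\beta M$, and its wedge metrics are modelled near $\beta M$ on
\begin{equation}\label{eq:wedge}
dr^2+r^2g_{\p M/\beta M}+\varphi^*g_{\beta M}.
\end{equation}
They take $L=G/K$ homogeneous, with structure group $G$ and a prescribed link metric. They show that two $\alpha$-invariants obstruct psc. In the simply connected case they prove the converse, provided that $L$ is an equivariant psc boundary or the bundle is null-bordant. For general links, or in higher depth, we know of no classification.

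A known difficulty stands in the way if the link metric is prescribed. Even for one cone point, one must decide whether a given psc metric on $\p M$ extends over $M$ when its index vanishes. This is the open question whether Stolz's group $R_n$ injects into $KO_n$; see \cite{RS}.

In this paper we prescribe only the bi-Lipschitz class of the metric, and in that setting we give a complete answer. We call the metrics in this class \emph{Lipschitz wedge metrics} (Definition \ref{def:lip}). They are smooth on the regular part, and they include all the metrics \eqref{eq:wedge}. They are the counterpart, for singular spaces, of the $L^\infty$ metrics in Schoen's conjecture \cite{LM,CFZ}. Our spaces are the depth-one spaces above and, in arbitrary depth, polyhedra with smooth regular part (Definition \ref{def:pm}).

Let $X$ be such a space, of dimension $n$, with singular locus $\beta X\neq\emptyset$ and regular part $Y=X\smallsetminus\beta X$. A spin structure on $Y$ gives a fundamental class $[Y]\in KO_n(X,\beta X)$, and we put
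\[
\alpha_\beta(X):=\p[Y]\in KO_{n-1}(\beta X).
\]
This class vanishes exactly when $[Y]$ comes from $KO_n(X)$. We write $\kappa_g$ for scalar curvature and $r$ for the distance to $\beta X$.

\begin{theorem}[Obstruction Theorem]\label{thm:obs}
Let $X$ be a spin pseudomanifold whose singular locus has codimension at least four. If $X$ has a Lipschitz wedge metric with scalar curvature bounded below, then $\alpha_\beta(X)=0$.
\end{theorem}

\begin{theorem}[Existence Theorem]\label{thm:ex}
Let $X$ be a spin pseudomanifold whose singular locus has codimension at least six. Assume that the regular part and all links are simply connected. If $\alpha_\beta(X)=0$, then $X$ has a Lipschitz wedge metric $g$ with $\kappa_g\ge c\,r^{-2}$ for some $c>0$.
\end{theorem}

The two theorems combine into the classification.

\begin{corollary}\label{cor:main}
Let $X$ be a spin pseudomanifold of any depth, with nonempty singular locus of codimension at least six and with simply connected regular part and links. The following are equivalent:
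\begin{enumerate}
\item[(i)] $X$ has a Lipschitz wedge metric of positive scalar curvature;
\item[(ii)] $X$ has a Lipschitz wedge metric with scalar curvature bounded below;
\item[(iii)] the $KO$-fundamental class of the regular part extends over $X$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:one}
Let $M_\Sigma$ have depth one, with $M$ spin and simply connected and with simply connected link $L$ of dimension $\ell\ge5$.
\begin{enumerate}
\item[(i)] If $\beta M$ is spin, then $M_\Sigma$ has a psc Lipschitz wedge metric if and only if the index of the vertical Dirac family vanishes in $KO^{-\ell}(\beta M)$.
\item[(ii)] If the link bundle has a fiberwise psc metric, then $M_\Sigma$ has a psc Lipschitz wedge metric. This applies to all $(L,G)$-fibered singularities of \cite{BPR1} with $\ell\geq 5$.
\end{enumerate}
\end{corollary}

\begin{remark}\leavevmode
\begin{enumerate}
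\item In part (ii) neither $\alpha_{\rm cyl}(M)$ nor $\alpha(\beta M)$ has to vanish. So the two obstructions of \cite{BPR1} depend on the finer form of the metric, and do not survive in its bi-Lipschitz class. We do not settle the existence problem for the well-adapted metrics of \cite{BPR1}.
\item The metrics that we construct are close to wedge metrics for the stratification of $\beta X$ by simplices. See Remark \ref{rem:cone}.
\item The condition $\alpha_\beta(X)=0$ cannot be checked one link at a time. In Example \ref{ex:sphere} it fails, although every link is a standard sphere.
\item The proof also gives an existence theorem for psc metrics on manifolds with corners, Theorem \ref{thm:corners}.
\end{enumerate}
\end{remark}

The closest existence result is due to Cecchini, Frenck and Zeidler \cite[Proposition 2.1]{CFZ}. They show that a closed simply connected manifold of dimension at least five has an $L^\infty$ psc metric with one cone point. Their idea, that a cone point can absorb the $\alpha$-invariant, reappears in the proof of Theorem \ref{thm:corners}. Surgery and bordism arguments for psc in the presence of boundaries, corners or Baas--Sullivan singularities are developed in \cite{Bo,ERW,Ha,RW}. Our homotopy-theoretic input is the work of Stolz, Jung and F\"uhring, recalled in Theorem \ref{thm:SJF}.

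On the analytic side, a $KO$-fundamental class was constructed in \cite{BPR2} for depth-one wedge metrics with a spectral gap on the links; see also \cite{dL}. That construction uses the edge calculus, which does not apply to our metrics. We use instead a conformal blow-up by a Green potential, a device familiar from work on $L^\infty$ metrics \cite{LM,WWX,BZ}.

Section \ref{sec:pm} fixes the spaces and the metrics. Section \ref{sec:setup} relates them to manifolds with corners, and Section \ref{sec:bordism} proves a bordism theorem for such manifolds. Theorem \ref{thm:obs} is proved in Section \ref{sec:obs} and Theorem \ref{thm:ex} in Section \ref{sec:ex}. Section \ref{sec:open} describes the cases that remain.

\section{Pseudomanifolds and the associated $KO$ class}\label{sec:pm}

Throughout, $a\approx b$ means that $a/b$ lies between two positive constants. Simply connected spaces are connected.

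\subsection{Spaces and metrics}
\begin{definition}\label{def:pm}
A \emph{pseudomanifold} is a compact connected space $X$ with a nonempty closed subset $\beta X$, such that $Y=X\smallsetminus\beta X$ is a dense smooth $n$-manifold. We require it to be of one of two kinds.
\begin{enumerate}
\item[(P)] $X$ is a finite simplicial complex, $\beta X$ is a subcomplex, and the smooth structure on $Y$ is compatible with its PL structure. Each simplex has its standard Euclidean metric.
\item[(W)] $X=M_\Sigma$ has depth one, $\beta X=\beta M$, and $Y$ has a metric of the form \eqref{eq:wedge} near $\beta M$. The link bundle is an arbitrary smooth bundle with closed fibers.
\end{enumerate}
The \emph{link} at $p\in\beta X$ is the intersection of $Y$ with a small sphere about $p$. Only its homotopy type matters, and in case (W) this is the homotopy type of $L$. We always assume that the links are connected. We call $X$ \emph{spin} if $Y$ has a given spin structure.
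\end{definition}

Compact Thom--Mather pseudomanifolds of any depth can be triangulated so as to be of kind (P); see \cite{Ve}. Let $d$ be the length metric on $Y$. Since the links are connected, the completion of $(Y,d)$ is $X$. Subdividing the triangulation, or changing the wedge metric, does not change the bi-Lipschitz class of $d$.

\begin{definition}\label{def:lip}
A \emph{Lipschitz wedge metric} on $X$ is a smooth Riemannian metric $g$ on $Y$ for which there is a bi-Lipschitz homeomorphism $h\co(Y,g)\to(Y,d)$ isotopic to the identity.
\end{definition}

We allow the isotopy because the smoothing of a PL manifold is natural only up to isotopy. It does not affect the fundamental class.

\subsection{The class $\alpha_\beta$}
We identify $KO_n(X,\beta X)$ with the analytic $K$-homology of $C_0(Y)$. Then $[Y]$ is the class of the $C\ell_n$-linear Dirac operator of any complete metric on $Y$. It agrees with the topological fundamental class given by the Atiyah--Bott--Shapiro orientation; see \cite{HR,BHS}.

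In case (W) it follows that $\alpha_\beta(X)=\varphi_*[\p M]$. If $\beta M$ is spin, Poincar\'e duality identifies $KO_{n-1}(\beta M)$ with $KO^{-\ell}(\beta M)$. By the index theorem for families, $\varphi_*[\p M]$ then corresponds to the index of the vertical Dirac family.

\begin{example}\label{ex:sphere}
There is a bundle $S^8\to E\to S^1$ whose total space is the connected sum of $S^8\times S^1$ with a homotopy $9$-sphere of nonzero $\alpha$-invariant \cite{Hi}. Make $E\times[0,1]$ simply connected by a spin surgery in its interior, and collapse the fibers at both ends. This gives a space $X$ with $\beta X=S^1\sqcup S^1$. On each circle, $\alpha_\beta(X)$ maps to $\alpha(E)\ne0$ in $KO_9$. By Theorem \ref{thm:obs}, no Lipschitz wedge metric on $X$ has scalar curvature bounded below.
\end{example}

\section{Geometric setup: manifolds with faces}\label{sec:setup}

\subsection{Cylindrical metrics}
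Let $V$ be a finite set. Write $O=[0,\infty)^V$, let $O^I=[0,\infty)^I\subset O$ for $I\subset V$, and put $|x|=\sum x_v$.

A \emph{manifold with faces} indexed by $V$ is a compact manifold with corners $M$ whose boundary is a union of faces $M_v$, $v\in V$. We require each $M_I=\bigcap_{v\in I}M_v$ to be empty or a face of codimension $|I|$, and we put $M_\emptyset=M$. Fix compatible collars and attach cylinders to all faces. This gives a smooth manifold without boundary
\[
M_\infty=\bigcup_{I\subset V}M_I\times O^I,
\]
with a proper continuous map $x\co M_\infty\to O$.

The \emph{nerve} of $M$ is the simplicial complex $K=\{I\ne\emptyset: M_I\neq\emptyset\}$, realized in $\{|x|=1\}$. The image of $x$ is the open cone $cK=\bigcup_{I\in K}O^I$. The map $x\mapsto x/(1+|x|)$ identifies $cK$ with $CK\smallsetminus K$, where $CK$ is the closed cone.

A metric on $M_\infty$ is \emph{cylindrical} if there is $T$ such that, for each $v$, it is a product $dx_v^2+g_v$ on $\{x_v\ge T\}$. Similarly, a map is cylindrical if it is independent of $x_v$ there. A \emph{psc metric on $M$} means a cylindrical psc metric on $M_\infty$. It induces psc metrics on all faces.

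We may always enlarge $T$ and replace $M$ by the diffeomorphic manifold $\{x_v\le T\text{ for all }v\}$. The metric then has the form $g_I+\sum_{v\in I}dx_v^2$ on $M_I\times O^I$, and each $g_I$ is a product near the faces of $M_I$. We make this shift of coordinates without comment.

Call a metric $\gamma$ on $O$ \emph{collared} if, for some $\delta>0$ and every $v$, it equals $dx_v^2+\gamma|_{x_v=0}$ on $\{x_v\le\delta\}$. For $\lambda>0$, let $\gamma_\lambda$ be $\lambda^2$ times the pullback of $\gamma$ by $x\mapsto x/\lambda$.

\begin{lemma}\label{lem:rescale}
Let $\Omega\subset O$ be a closed domain, and suppose that compatible psc metrics $g_I$ are given on all $M_I$ with $O^I\cap\Omega\ne\emptyset$. Let $\gamma$ be a collared metric such that each $\gamma|_{O^I}$ has bounded scalar curvature on $O^I\cap\Omega$. Then the metrics $g_I+\gamma_\lambda|_{O^I}$ fit together to a smooth metric on $x^{-1}(\lambda\Omega)$. For large $\lambda$, its scalar curvature is bounded below by a positive constant independent of $\lambda$.
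\end{lemma}
\begin{proof}
Near the interface between the pieces indexed by $I$ and $I\cup\{v\}$, both metrics equal $g_{I\cup\{v\}}+dx_v^2+\gamma_\lambda|_{O^I}$. The scalar curvature on the piece indexed by $I$ is $\kappa_{g_I}+O(\lambda^{-2})$.
\end{proof}

We fix a smooth function $\chi\co\bR\to[0,\infty)$ with $\chi=0$ on $(-\infty,\frac12]$, with $\chi'>0$ on $(\frac12,\infty)$, and with $\chi(s)=s$ for $s\ge1$.

\subsection{From cylinders to cones}
Let $\bar g$ be any cylindrical metric on $M_\infty$. Put $\xi=\sum x_v\p_{x_v}$ and $r=(1+|x|)^{-1}$, and define a norm on tangent vectors by
\[
\|w\|=\min_{a\in\bR}\bigl(|a|+|w-a\xi|_{\bar g}\bigr).
\]
Up to constant factors, $\|\cdot\|$ and $r$ do not depend on $\bar g$, and they are unchanged by shifting or dilating the coordinates $x_v$. We call $r\|\cdot\|$ the \emph{conic norm}. On $O$ we define $\|\cdot\|$ in the same way, using the Euclidean metric.

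\begin{lemma}\label{lem:gamma}
Let $f$ be either $\chi$ or the identity function. On $O$ put
\[
t=\log\Bigl(1+\sum_v f(x_v)\Bigr),\qquad
\gamma=dt^2+\sum_v\bigl(dx_v-f(x_v)\,dt\bigr)^2 .
\]
Then $|\cdot|_\gamma\approx\|\cdot\|$. If $f=\chi$, then $\gamma$ is collared. Moreover, on each $O^I$, the curvature of $\gamma$ and the gradient and Hessian of $t$ are then bounded.
\end{lemma}
\begin{proof}
Put $\theta_v=dx_v-f(x_v)dt$, and note that $f(s)-s$ is bounded. For a Euclidean unit vector $w$ we have $dt(w)=O(e^{-t})$, so $\theta_v(w)=O(1)$. Also $dt(\xi)=1+O(e^{-t})$, so $\theta_v(\xi)=O(1)$. Hence $|\cdot|_\gamma\le C\|\cdot\|$. Conversely, for any $w$ take $a=dt(w)$. Then
\[
dx_v(w-a\xi)=\theta_v(w)+a\bigl(f(x_v)-x_v\bigr),
\]
which gives $\|w\|\le C|w|_\gamma$.

Now let $f=\chi$. Where $x_v\le\frac12$, the function $t$ is independent of $x_v$ and $\theta_v=dx_v$. So $\gamma$ is collared.

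To bound the curvature, treat $t$ as an independent variable. The same formula defines a metric on $\bR^I\times\bR$, with orthonormal frame
\[
e_v=\p_{x_v},\qquad e_0=\p_t+\sum\chi(x_v)\p_{x_v}.
\]
The only nonzero brackets are $[e_v,e_0]=\chi'(x_v)e_v$. The functions $\chi'$, $\chi''$ and $\chi\chi''$ are bounded. So the connection coefficients in this frame and the curvature are bounded.

Our space $(O^I,\gamma)$ lies in the hypersurface $H=0$, where $H=1+\sum\chi(x_v)-e^t$. We compute
\[
e_vH=\chi'(x_v),\qquad e_0H=H-1+\sum\chi(x_v)\bigl(\chi'(x_v)-1\bigr).
\]
Thus the first and second derivatives of $H$ in the frame are bounded along $H=0$. There $dH\ne0$, and $|dH|\geq1$ as soon as some $x_v\ge1$. So the second fundamental form is bounded. The Gauss equation now bounds the curvature of $\gamma$. The bounds on $t$ follow as well, since $dt$ belongs to the dual coframe.
\end{proof}

\begin{proposition}\label{prop:cone}
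If $M$ has a psc metric, then $M_\infty$ has a smooth metric $g$ with $|\cdot|_g\approx r\|\cdot\|$ and $\kappa_g\ge c\,r^{-2}$ for some $c>0$.
\end{proposition}
\begin{proof}
Take $\gamma$ and $t$ from Lemma \ref{lem:gamma} with $f=\chi$. Let $g_\lambda$ be the metric given by Lemma \ref{lem:rescale} for $\Omega=O$, with $\kappa_{g_\lambda}\geq\kappa_0>0$. The function $t_\lambda=t(x/\lambda)$ is smooth on $M_\infty$. With respect to $g_\lambda$, both $|dt_\lambda|^2$ and $\Delta t_\lambda$ are $O(\lambda^{-2})$. Hence $g=e^{-2t_\lambda}g_\lambda$ satisfies
\[
\kappa_g\ge e^{2t_\lambda}\bigl(\kappa_0-O(\lambda^{-2})\bigr).
\]
Fix $\lambda$ large. Then $e^{-t_\lambda}\approx r$ and $|\cdot|_{g_\lambda}\approx\|\cdot\|$, which proves the proposition.
\end{proof}

\begin{remark}\label{rem:cone}
Let $I\in K$, and consider the region where $x_v\ge\lambda$ for all $v\in I$. Put $u_v=e^{-t_\lambda}x_v/\lambda$. The terms of $g$ that involve these $x_v$ add up to $\lambda^2\sum_{v\in I}du_v^2$, and
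\[
\sum_{v\in I}u_v=1-e^{-t_\lambda}\Bigl(1+\sum_{w\notin I}\chi(x_w/\lambda)\Bigr).
\]
So on this region $g$ is the product of a flat metric of dimension $|I|-1$ with a metric that is homogeneous of degree two under dilations. If $I$ is maximal, the second factor is an exact cone over a multiple of $(M_I,g_I)$.
\end{remark}

\subsection{Every pseudomanifold comes from a manifold with faces}
\begin{proposition}\label{prop:model}
For every pseudomanifold $X$ there are a manifold with faces $M$, with nerve $K$, and a homeomorphism $h\co M_\infty\to Y$ with the following properties.
\begin{enumerate}
\item $h$ is isotopic to a diffeomorphism.
\item $h$ is bi-Lipschitz from the conic norm to $d$, and $r\approx d(h(\cdot),\beta X)$.
\item The map $x/(1+|x|)$ extends, through $h$, to a map $X\to CK$ that takes $\beta X$ homeomorphically onto $K$.
\item Each $M_I$, $I\in K$, is homotopy equivalent to a link.
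\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Case} (P). Subdivide so that $\beta X$ is a full subcomplex. Let $V$ be its set of vertices, and let $A$ be the subcomplex of simplices disjoint from it. In barycentric coordinates, each point of $Y$ is uniquely of the form
\[
z=\frac{a+\sum y_ve_v}{1+|y|},\qquad a\in A,\quad y\in O .
\]
In the coordinates $(a,y)$, the set $\{y_v>0\}$ is a product with factor $(0,\infty)$. So $Y=M_\infty$ for the PL manifold with faces $M=\{y_v\le1\text{ for all }v\}$, with $x_v=\max(y_v-1,0)$. The nerve is $\beta X$. The face $M_I$ is a deformation retract of the part of $Y$ in the open star of $I$. This gives (3) and (4), with $h$ the identity.

With $t=\log(1+|y|)$ we have
\[
|dz|^2=e^{-2t}\Bigl(|da-a\,dt|^2+\sum(dy_v-y_vdt)^2\Bigr).
\]
The coordinates of $a$ add up to $1$ and those of $da$ to $0$, so $|da-a\,dt|\approx|da|+|dt|$. Lemma \ref{lem:gamma} now gives (2) for the piecewise Euclidean cylindrical metric $|da|^2+|dy|^2$.

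It remains to smooth $M$. By \cite{HM}, concordance classes of smoothings of a PL manifold correspond to homotopy classes of lifts of its stable tangent bundle to $BO$. This also holds in relative form, and concordant smoothings are isotopic. Restrict the lift given by $Y$ to the faces of $M$. Smooth these faces in order of increasing dimension, each as a product near the faces already treated. The resulting smoothing of $M_\infty$ has the given lift, because $M$ is a deformation retract of $M_\infty$. This proves (1). Since the faces are compact, a smooth cylindrical metric is comparable with the piecewise Euclidean one, so (2) persists.

The same argument applies if $Y$ has a compact boundary, near which nothing is changed.

\emph{Case} (W). Write the link bundle as $E\to B$ and choose a connection on it. Take a fine smooth triangulation of $B$, and triangulate $B\times[0,1]$ without adding vertices. Apply case (P) to this complex, with singular locus $B\times\{0\}$. We obtain a manifold $Q$ with cylindrical ends and boundary $B\times\{1\}$, and a homeomorphism $h_0\co Q\to B\times(0,1]$.

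Let $p_0\co Q\to B$ be the first component of $h_0$. Truncating the coordinates $x_v$ moves each point within a simplex. So we can approximate $p_0$ by a smooth cylindrical map $p_1\co Q\to B$ that agrees with it near $\p Q$ and is uniformly closer to it than half the injectivity radius of $B$. Both maps are Lipschitz for the norm $\|\cdot\|$. For $p_0$ this follows from (2) and $r\le1$. For $p_1$ it holds because $dp_1(\xi)$ is bounded.

The total space of $p_1^*E$ has cylindrical ends. Glue it along $E$ to the resolution of $X$, and take the result as $M_\infty$. Parallel transport along the short geodesics from $p_1$ to $p_0$ gives a homeomorphism
\[
p_1^*E\longrightarrow p_0^*E\cong E\times(0,1],
\]
which we extend by the identity to get $h$.

On either bundle, split a tangent vector into its projection $w_Q$ to $Q$ and its vertical part $w_L$. The transport changes $w_L$ by a uniformly bounded isomorphism and by a term of size $O(|dp_0(w_Q)|+|dp_1(w_Q)|)=O(\|w_Q\|)$. So it is bi-Lipschitz for the norms $r(\|w_Q\|+|w_L|)$. On $p_1^*E$ this norm is comparable with the conic norm, and on $p_0^*E$ it is comparable with \eqref{eq:wedge}. This gives (2), and (3) is inherited from $Q$.

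For (1), cover an isotopy from $h_0$ to a diffeomorphism by bundle isomorphisms, and then deform the last of these to a smooth one. For (4), note that each proper face of $M$ is an $L$-bundle over a contractible face of $Q$.
\end{proof}

\section{Bordism theory for manifolds with faces}\label{sec:bordism}

\subsection{Extending a metric across one free face}
\begin{lemma}\label{lem:extend}
Let $W$ be a manifold with faces indexed by $V'\sqcup\{z\}$, with $\dim W\ge6$. Suppose that $(W,W_z)$ is $2$-connected, and that the faces $W_v$, $v\in V'$, have psc metrics which agree on their intersections. Then $W$ has a psc metric that induces the given ones.
\end{lemma}
\begin{proof}
We are given the metrics $g_I$ for all $I$ that meet $V'$. Put $\sigma=\sum_{v\in V'}\chi(x_v)$. This function has no critical points where it is positive.

In the $(\sigma,x_z)$-quadrant, choose a smooth curve along which both coordinates are nondecreasing. It should leave $(1,0)$ vertically and coincide with the line $x_z=1$ for $\sigma\ge2$. Let $S\subset O$ be the preimage of this curve, and let $\Omega$ be the preimage of the closed region below it and to its right. Then $\Omega\cap\{\sigma\le3\}$ is compact, and $\Omega$ meets $O^I$ only if $I$ meets $V'$.

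There is a collared metric $\gamma$ that is a product near $S$ and is Euclidean where $\sigma\ge3$. Indeed, take a defining function for $S$ that depends only on $(\sigma,x_z)$. Choose it to depend only on $\sigma$ near $x_z=0$, and to equal $x_z-1$ for $\sigma\geq 2$. Its normalized gradient flow gives a tubular neighborhood of $S$ that respects the collars of the coordinate hyperplanes. Put the product metric on this neighborhood and patch it with the Euclidean metric.

By Lemma \ref{lem:rescale}, for large $\lambda$ the manifold $A=x^{-1}(\lambda\Omega)$ has a psc metric. It is a product near $Z_0=\p A$, and it is the given metric outside a compact set.

For $l>0$, let $C$ be the closure of $\{x_z\le\lambda+l\}\smallsetminus A$. It is a bordism from $Z_0$ to $Z_1=\{x_z=\lambda+l\}$, and outside a compact set it is a product with an interval of length $l$. Contracting the coordinates $x_v$, $v\in V'$, shows that $(C,Z_1)\simeq(W,W_z)$. By handle trading \cite{Wa}, $C$ is therefore obtained from a collar of $Z_0$ by attaching finitely many handles of codimension at least three, all within a compact set.

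Now apply the surgery theorem in its form for traces \cite{GL,Ga}. It extends the metric of $Z_0$ to a psc metric on $C$ that is a product near both ends. Outside a compact set, this is the product of the metric of $Z_0$ with an interval, and we choose $l$ to be the length of that interval. Finally extend the metric as a product over $Z_1\times[0,\infty)$. The result is a cylindrical psc metric on $W_\infty$ with the required restrictions.
\end{proof}

\subsection{The bordism theorem}
Let $K$ be a simplicial complex with vertex set $V$. Let $M'$ and $M$ be spin manifolds with faces whose nerves lie in $K$. A \emph{$K$-bordism} from $M'$ to $M$ is a spin manifold $W$ with faces indexed by $V\sqcup\{0,1\}$. We require that $W_0=M'$ and $W_1=M$ be disjoint, and that $W_I=\emptyset$ for every nonempty $I\subset V$ not in $K$.

\begin{theorem}[Bordism Theorem]\label{thm:bordism}
Let $M$ be a spin manifold with faces, with nerve $K$. Assume that $M_I$ is simply connected and of dimension at least five for every $I\in K\cup\{\emptyset\}$. If $M$ is $K$-bordant to a manifold $M'$ with a psc metric, then $M$ has a psc metric.
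\end{theorem}
\begin{proof}
Let $W$ be a $K$-bordism. We first show that a spin surgery in the interior of a face $W_I$, $I\subset V$, is realized by a modification of $W$ that changes only the faces $W_J$ with $J\subset I$.

Let $T$ be the trace of the surgery. Choose a Morse function $\tau\co T\to[0,1]$ with one critical point, of value $\frac12$, which away from the surgery region is the projection of the product with $[0,1]$. Choose a smooth function $b\co[0,\infty)\to[0,1]$ that is $0$ near $0$ and $1$ on $[1,\infty)$, with $b'>0$ wherever $0<b<1$. For $I\ne\emptyset$, replace the piece $W_I\times O^I$ of $W_\infty$ by
\[
\Bigl\{(q,x)\in T\times O^I:\ \tau(q)=\prod_{v\in I}b(x_v)\Bigr\}.
\]
The product on the right has nonzero differential where it equals $\frac12$, so this is a smooth spin manifold. It agrees with $W_I\times O^I$ away from the surgery region, and also wherever some $x_v$ with $v\in I$ is small. It is a product in $x_v$ for $x_v\ge1$, and its face indexed by $I$ is the result of the surgery. This proves the claim; for $I=\emptyset$ there is nothing to prove.

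For $I\in K\cup\{\emptyset\}$, the face $W_I$ is spin and has dimension at least six. It can therefore be made $2$-connected by spin surgeries in its interior. We treat the sets $I$ in order of decreasing cardinality, so that later steps do not disturb earlier ones. Since $M_I$ is simply connected, every pair $(W_I,M_I)$ is then $2$-connected.

Go through the sets $I$ once more in the same order. At stage $I$, the faces $M'_I$ and $W_{I\cup\{v\}}$ of $W_I$ already have compatible psc metrics. The only other face is $M_I$. Lemma \ref{lem:extend} extends these metrics over $W_I$. The last stage, $I=\emptyset$, gives a psc metric on $W$ and hence on its face $M$.
\end{proof}

\subsection{Proper maps to the cone}\label{ss:proper}
We shall obtain $K$-bordisms from proper maps. Let $Z$ be a spin manifold and $x\co Z\to cK\subset\bR^V$ a smooth proper map. By Sard's theorem there is $c\in(1,\infty)^V$ such that $(c_v)_{v\in I}$ is a regular value of $(x_v)_{v\in I}$ for every $I$.

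Choose smooth functions $b_v$ that map $(-\infty,0)$ diffeomorphically onto $(-\infty,c_v)$ and equal $c_v$ on $[0,\infty)$. Put
\[
Z^c=\{(p,y)\in Z\times\bR^V:\ x_v(p)=b_v(y_v)\text{ for all }v\}.
\]
This is a smooth spin manifold. Indeed, the equations with $y_v<0$ can be solved for $y_v$, and the remaining ones are independent by the choice of $c$. The part $\{y_v>0\}$ is a product in $y_v$, and the part where all $y_v\le1$ is compact. So $Z^c$ is a manifold with faces with its cylinders attached, and its nerve lies in $K$. For any metric on $Z$, the metric induced from $Z\times\bR^V$ is cylindrical.

If $Z=M_\infty$, with the smooth map $(\chi(x_v))_v$, then $Z^c\cong M_\infty$. The construction also applies to a bordism with a proper map to $cK$, and turns it into a $K$-bordism. The map on the bordism can be made smooth: approximate each coordinate by a smooth nonnegative function without enlarging its support.

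Finally, proper maps from spin $n$-manifolds to $cK$, up to proper bordism, form the group $\Omega_n^\spin(CK,K)$. If $K\neq\emptyset$, then $\Omega_n^\spin(K)\to\Omega_n^\spin(CK)$ is onto. Hence
\begin{equation}\label{eq:inj}
\p\co\Omega_n^\spin(CK,K)\longrightarrow\Omega_{n-1}^\spin(K)\quad\text{is injective.}
\end{equation}

\section{$KO$-obstructions for Lipschitz wedge metrics}\label{sec:obs}

In this section $\beta X$ has codimension at least four, and $g$ is a Lipschitz wedge metric with $\kappa_g$ bounded below. We use the homeomorphism of Definition \ref{def:lip} to identify the completion of $(Y,g)$ with $X$. This identification preserves $[Y]$. Distances refer to $g$, and $\Delta=d^*d$.

\begin{lemma}\label{lem:green}
There is a smooth positive function $u$ on $Y$ with $u\approx r^{-3/2}$ and $\Delta u\ge(c\,r^{-2}-1)u$ for some $c>0$.
\end{lemma}
\begin{proof}
Locally, $X$ is bi-Lipschitz to a polyhedron of pure dimension $n$. Because the links are connected, this polyhedron is admissible: any two $n$-simplices in the star of a point are joined, within that star, by a chain of $n$-simplices meeting in $(n-1)$-faces. Hence small balls of radius $R$ have volume $\approx R^n$ and satisfy a scale-invariant Poincar\'e inequality \cite{EF,PS}.

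Both properties are bi-Lipschitz invariant, so they hold for $g$. By \cite{Stu}, the heat kernel of the Dirichlet form of $g$ on $X$ has two-sided Gaussian bounds for times at most $1$. Integrating in time, we find that the Green kernel of $\Delta+1$ satisfies $\Gamma(p,q)\approx d(p,q)^{2-n}$.

Choose a smooth function $\rho\approx r$ on $Y$ and put
\[
u(p)=\int_Y\Gamma(p,q)\,\rho(q)^{-7/2}\,dq .
\]
The ball $B(p,r(p)/2)$ contributes $\approx r(p)^{-3/2}$. To estimate the rest, use the codimension hypothesis in the form
\[
\operatorname{vol}\bigl(B(p,R)\cap\{r<\delta\}\bigr)\le C\delta^4R^{n-4}\qquad(\delta\le3R).
\]
Summing over dyadic values of $\delta$ gives $\int_{B(p,R)}r^{-7/2}\le CR^{n-7/2}$ for $R\ge r(p)/2$. So the dyadic annulus of radius $R$ about $p$ contributes at most $CR^{-3/2}$. Summing over these annuli gives $u\approx r^{-3/2}$.

On $Y$ we have $\Delta u+u=\rho^{-7/2}$ in the sense of distributions. So $u$ is smooth and satisfies the stated inequality.
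\end{proof}

Put $w=u^{2/3}\approx r^{-1}$ and $\hat g=w^2g$. The metric $\hat g$ is complete. Let $D$ and $\hat D$ be the $C\ell_n$-linear Dirac operators of $g$ and $\hat g$.

\begin{lemma}\label{lem:gap}
Zero is not in the essential spectrum of $\hat D$.
\end{lemma}
\begin{proof}
By conformal covariance, $\hat D$ is unitarily equivalent to $w^{-1/2}Dw^{-1/2}$ on $L^2(Y,g)$. It suffices to bound this operator below on spinors supported outside some compact subset of $Y$; see \cite{An}.

Put $a=|du|/u$. For a compactly supported Lipschitz function $f$, the substitution $f=u^{1/2}f_1$ and integration by parts give
\[
\int|df|^2\ge\int\frac{\Delta(u^{1/2})}{u^{1/2}}f^2=\int\Bigl(\frac{a^2}4+\frac{\Delta u}{2u}\Bigr)f^2 .
\]
Since $\kappa_g$ is bounded below, Lemma \ref{lem:green} gives $c_1>0$ such that
\[
\frac{\Delta u}{2u}+\frac{\kappa_g}{4}\ge c_1^2w^2
\]
outside a compact set. Let $\psi$ be a smooth compactly supported spinor that vanishes on this set. The Schr\"odinger--Lichnerowicz formula and Kato's inequality $|\nabla\psi|\ge|d|\psi||$ yield
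\begin{equation}\label{eq:hardy}
\|D\psi\|_2^2\ge\tfrac14\|a\psi\|_2^2+c_1^2\|w\psi\|_2^2 .
\end{equation}

Now write $\phi=w\psi$. Since $w^{1/2}=u^{1/3}$, we have
\[
w^{-1/2}D(w^{-1/2}\phi)=D\psi+\tfrac13\,{\rm cl}(du/u)\psi .
\]
By \eqref{eq:hardy}, the last term has norm at most $\frac23\|D\psi\|_2$. Using \eqref{eq:hardy} again,
\[
\|w^{-1/2}Dw^{-1/2}\phi\|_2\ge\tfrac13\|D\psi\|_2\ge\tfrac13c_1\|\phi\|_2. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obs}]
We extend the Dirac class over $X$ by the standard argument for functions of vanishing variation; compare \cite{HR}. Put
\[
F_\varepsilon=\hat D(\hat D^2+\varepsilon^2)^{-1/2},\qquad F=\operatorname{sign}\hat D.
\]
By Lemma \ref{lem:gap}, $F_\varepsilon\to F$ in norm as $\varepsilon\to0$, and $F^2-1$ has finite rank. The operator $F$ is self-adjoint, odd and $C\ell_n$-linear.

Let $f$ be a Lipschitz function on $X$. Then $|df|_{\hat g}\le C/w$, which tends to zero at infinity in $Y$. After complexifying, Rellich's lemma shows that
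\[
[(\hat D\pm i\mu)^{-1},f]=-(\hat D\pm i\mu)^{-1}\,{\rm cl}(df)\,(\hat D\pm i\mu)^{-1}
\]
is compact, with norm $O(\mu^{-2})$. We also have
\[
F_\varepsilon=\frac1\pi\int_0^\infty\bigl((\hat D+i\mu)^{-1}+(\hat D-i\mu)^{-1}\bigr)\,ds,\qquad \mu=\sqrt{\varepsilon^2+s^2}.
\]
So $[F_\varepsilon,f]$ is a norm-convergent integral of compact operators. Hence $[F,f]$ is compact, and by density this holds for all $f\in C(X)$. Thus $F$ defines a class in $KO_n(X)$.

For $f\in C_0(Y)$, the operator $f(F-F_1)$ is compact, again by Rellich's lemma. So this class restricts to the Dirac class $[Y]\in KO_n(X,\beta X)$. By exactness, $\p[Y]=0$.
\end{proof}

\section{Existence theorems}\label{sec:ex}

\subsection{The kernel of the $ko$-orientation}
We need the following description of the kernel of $\Omega^\spin_*\to ko_*$. Part (i) is due to Stolz \cite{St2}; see also \cite{KS}. Part (ii) expresses the identification of $ko[\frac12]$ with a Baas--Sullivan bordism theory, due to Jung and F\"uhring \cite{RS,Fu}.

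\begin{theorem}\label{thm:SJF}
Let $K$ be a finite complex, and let $a\in\Omega_m^\spin(K)$ have image zero in $ko_m(K)$.
\begin{enumerate}
\item[(i)] Some odd multiple of $a$ is represented by the total space $N$ of an $\HP^2$-bundle $N\to N_0$ with structure group $PSp(3)$, together with a map to $K$ that factors through $N_0$.
\item[(ii)] There are closed spin psc manifolds $P_1,\dots,P_k$ such that, for some $j$, the class $2^ja$ vanishes in the spin bordism group of $K$ with Baas--Sullivan singularities of types $P_1,\dots,P_k$.
\end{enumerate}
\end{theorem}

We put (ii) in a convenient form. It says that a closed manifold representing $2^ja$ is one face of a spin manifold $U$ with a map to $K$. The other faces, indexed by $1,\dots,k$, have compatible decompositions $U_J\cong\prod_{i\in J}P_i\times\beta_JU$, and on $U_J$ the map factors through $\beta_JU$.

Proceed by induction on the dimension of these faces. We choose collars and a cylindrical metric that respect the decompositions and induce the given psc metric on each factor $P_i$. We also make the map smooth and cylindrical, keeping its factorizations. Let $y_i$ be the cylinder coordinates. Then $2^ja$ is represented, up to orientation, by the closed hypersurface $N=\{\sum\chi(y_i)=k\}$.

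The open sets $\{y_i>0\}$ of $N$ are Riemannian products with factor $P_i$, compatibly on overlaps. The map to $K$ and all the functions $y_{i'}$ are constant along these factors. At each point of $N$ some $y_i$ is at least $1$. Choose smooth functions $f_i=f_i(y_i)$ with values in $[0,1]$, equal to $0$ for $y_i\le\frac12$ and to $1$ for $y_i\ge1$.

Call a closed spin manifold $N$ with a smooth map $f\co N\to K\subset\bR^V$ \emph{special} if it is a disjoint union of manifolds of this type and of the type in (i). Since an odd number and a power of $2$ are coprime, every class $a$ as in Theorem \ref{thm:SJF} has a special representative.

For special $(N,f)$ and a vertex $e$ of $K$, define a smooth proper map
\begin{equation}\label{eq:x}
x\co N\times\bR\to cK,\qquad x(p,s)=\chi(s)f(p)+\chi(-s)e .
\end{equation}

\begin{lemma}\label{lem:special}
For every regular $c$ as in \S\ref{ss:proper}, the manifold $(N\times\bR)^c$ has a cylindrical psc metric.
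\end{lemma}
\begin{proof}
In type (i), $(N\times\bR)^c$ is an $\HP^2$-bundle over $(N_0\times\bR)^c$, pulled back from $N_0$. Use a cylindrical metric on the base and a connection pulled back from $N_0$, and shrink the fibers. The resulting metric is cylindrical. By O'Neill's formula it has psc once the fibers are small.

In the second type, $x$ is constant along the local factors $P_i$. So $(N\times\bR)^c$, with its induced cylindrical metric, inherits the local Riemannian product decompositions. Following the idea of \cite{Fu}, multiply the metric of the factor $P_i$ by $\varepsilon^{2f_i}$. The new metric is cylindrical, and locally it is a multiply warped product. Its scalar curvature is
\[
\sum_i\varepsilon^{-2f_i}\kappa_{P_i}+O(1+\log^2\varepsilon),
\]
where the sum runs over the factors present at the given point. The error is uniform because all data are cylindrical. Every term of the sum is positive, and some $f_i$ equals $1$. So the scalar curvature is positive for small $\varepsilon$.
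\end{proof}

\subsection{Existence on manifolds with faces}
Let $M$ be a spin $n$-manifold with faces, with nerve $K$. Denote by $a(M)\in\Omega_{n-1}^\spin(K)$ the boundary of the class of $x\co M_\infty\to cK$.

\begin{theorem}\label{thm:corners}
Assume that $K\ne\emptyset$, and that $M$ and all its nonempty faces are simply connected and of dimension at least five. If $a(M)$ has image zero in $KO_{n-1}(K)$, then $M$ has a psc metric.
\end{theorem}
\begin{proof}
The cofiber of $ko\to KO$ has homotopy groups only in negative degrees, and $\dim K\le n-6$. So $ko_{n-1}(K)\to KO_{n-1}(K)$ is injective, and $a(M)$ has image zero in $ko_{n-1}(K)$. Choose a special representative $(N,f)$ of $a(M)$.

Since $a(M)$ lies in the image of $\p$, the manifold $N$ is a spin boundary. The boundary of the class of the map \eqref{eq:x} is therefore
\[
[N,f]-[N,e]=a(M).
\]
By \eqref{eq:inj}, $N\times\bR$ and $M_\infty$ are properly bordant over $cK$. By \S\ref{ss:proper}, $M$ is then $K$-bordant to the manifold with faces underlying $(N\times\bR)^c$. This manifold has a psc metric by Lemma \ref{lem:special}. Theorem \ref{thm:bordism} completes the proof.
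\end{proof}

It is \eqref{eq:inj} that explains why the interior of $M$ contributes no obstruction. Any closed spin manifold can be moved off to infinity along a ray of $cK$.

\subsection{Existence on pseudomanifolds}
\begin{proof}[Proof of Theorem \ref{thm:ex}]
Take $M$ and $h$ from Proposition \ref{prop:model}. By (1) and (4), $M$ is spin, and $M$ and its nonempty faces are simply connected. By (3), every face has dimension at least $n-1-\dim\beta X\ge5$.

By (1), (3) and the naturality of $\p$, the image of $a(M)$ in $KO_{n-1}(K)\cong KO_{n-1}(\beta X)$ is $\alpha_\beta(X)$, which vanishes. So Theorem \ref{thm:corners} gives a psc metric on $M$. Proposition \ref{prop:cone} turns it into a metric $g$ on $M_\infty$ that is comparable with the conic norm and satisfies $\kappa_g\ge c\,r^{-2}$.

Transfer $g$ to $Y$ by a diffeomorphism isotopic to $h$. By (2), the result is a Lipschitz wedge metric, and $r$ is comparable with its distance to $\beta X$.
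\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:main} and \ref{cor:one}]
In Corollary \ref{cor:main}, (i) trivially implies (ii). Theorem \ref{thm:obs} shows that (ii) implies (iii), and Theorem \ref{thm:ex} shows that (iii) implies (i).

Corollary \ref{cor:one}(i) follows from Corollary \ref{cor:main} and the description of $\alpha_\beta$ in Section \ref{sec:pm}. For (ii), scale the fiberwise psc metric so that its scalar curvature $\kappa_L$ is at least $\ell(\ell-1)$. The metric \eqref{eq:wedge} then has scalar curvature
\[
(\kappa_L-\ell(\ell-1))\,r^{-2}+O(1),
\]
which is bounded below. Now apply Corollary \ref{cor:main}.
\end{proof}

\section{Outlook: small links and fundamental groups}\label{sec:open}

The bound on the codimension in Theorem \ref{thm:ex} is used to perform surgery on the links. In depth one it excludes little. A simply connected link of dimension two or three is a sphere, and the link bundle is linear, by the theorems of Smale, Hatcher and Perelman. Then $M_\Sigma$ is a smooth manifold, and $\alpha_\beta$ vanishes. If $M$ is simply connected and $n\ge5$, a psc Lipschitz wedge metric is given by \cite[Proposition 2.1]{CFZ}, with the cone point placed in $\beta M$. So in depth one only four-dimensional links are left out.

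Theorem \ref{thm:obs} makes no assumption on fundamental groups. Suppose that the links are simply connected but $\pi=\pi_1(Y)$ is not trivial. The natural invariant is then the image of the fundamental class in $ko_n(B\pi,\beta X)$, which for trivial $\pi$ carries the same information as $\alpha_\beta(X)$. We expect the method of this paper to extend to that case. Links that are not simply connected, such as those of orbifolds, would bring in the Gromov--Lawson--Rosenberg problem for their fundamental groups.

\end{document}
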